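\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}[subsection]
\newcommand{\proj}{\mathbb P}
\newcommand{\grass}{\mathbb G}
\newcommand{\com}{\mathbb C}
\newcommand{\M}{\overline M}
\newcommand{\oh}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rarr}{\rightarrow}

\begin{document}
\title{Gromov--Witten Invariants of Grassmannians as Chern Numbers over $\M_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{{\bf Introduction}}

All stacks below are defined over $\com$, and all Chow groups have rational coefficients. Let $\grass=\grass(k,N)$ be the Grassmannian of $k$-dimensional subspaces of $\com^N$. Fix $g\geq 0$, $d\geq 0$ and $n\geq 1$ with $2g-2+n>0$, and put $D=3g-3+n$. Fix partitions $\lambda^1,\ldots,\lambda^n$ in the $k\times(N-k)$ rectangle and integers $b_1,\ldots,b_n\geq 0$ with sum $b$, subject to
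\begin{equation}\label{dim}
\sum_i|\lambda^i|+b=Nd+k(N-k)(1-g)+D.
\end{equation}
Let $\psi_i$ be the cotangent classes of $\M_{g,n}$, and let $\Psi=\prod\psi_i^{b_i}$. The same letter denotes any pull-back of $\Psi$. The corresponding Gromov--Witten invariant is
$$I=\int_{[\M_{g,n}(\grass,d)]^{vir}}\Psi\cdot\prod_i ev_i^*(\sigma_{\lambda^i}).$$

For $k=1$ and $g=b=0$, the number $I$ counts rational curves in projective space meeting general linear spaces. These counts are the input of Pandharipande's algorithm for the characteristic numbers [P1], where they are supplied by the recursion of [K-M]. For $\grass=\proj^2$ and arbitrary $g$, the invariants include the Severi degrees. In general, $I$ can be evaluated by torus localization as a sum over graphs [G-P]. It is shown here that $I$ is a single Chern number on a moduli space of sheaves which involves no maps to $\grass$.

The sheaves are the following. Put
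$$c_{i,a}=\lambda^i_a+k-a,\qquad\text{so that}\qquad N>c_{i,1}>\cdots>c_{i,k}\geq 0.$$
Let $(C,p_1,\ldots,p_n)$ be a stable curve. For a component $v$, let $g_v$ be the genus of its normalization, $s_v$ the number of branches of nodes on it, $n_v$ the number of its markings, and $b_v$ the sum of their $b_i$. Put $\omega_v=2g_v-2+s_v$ and
$$u_v=\frac{N-k}{2}\,\omega_v-\frac{k-1}{2}\,n_v-\frac1k\Big(\frac32\,\omega_v+n_v-b_v\Big).$$
A {\em parabolic sheaf} will mean a torsion free sheaf $S$ on $C$, of rank $k$ on every component and of degree $-d$, with complete flags $S_{i,1}\subset\cdots\subset S_{i,k}=S_{p_i}$ in the fibers at the markings. Let $Q$ be a torsion free quotient of $S$, of rank $j_v$ on $v$. Let $c_i(Q)$ be the sum of the $c_{i,a}$ over those $a$ for which $S_{i,a}$ and $S_{i,a-1}$ have different images in $Q_{p_i}$. Define
$$\deg Q=\chi(Q)+\frac12\sum_v j_v\omega_v,\qquad
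\Theta(Q)=N\deg Q+\sum_i c_i(Q)+\sum_v j_vu_v .$$
Equation (\ref{dim}) says exactly that $\Theta(S)=0$. The sheaf $S$ is {\em stable} (resp.\ {\em semistable}) if $\Theta(Q)>0$ (resp.\ $\geq0$) for all $Q\neq 0,S$. On a nonsingular curve this is ordinary parabolic stability for the weights $c_{i,a}/N$.

Let $\UU\rarr\M_{g,n}$ be the universal moduli space of these sheaves. Strictly semistable cases are settled by a small perturbation, as explained in section (\ref{par}). The stack $\UU$ is proper, and it is empty or of dimension
$$m=D+k^2(g-1)+1+n\binom k2 .$$
Let $\pi$ be the universal curve over $\UU$, let $\Ss$ be the universal sheaf, and let $x_{i,a}=-c_1(\Ss_{i,a}/\Ss_{i,a-1})$.

\begin{pr}\label{main}
Assume $k\neq 2$ or $g=0$. Then
\begin{equation}\label{formula}
I=\int_{\UU}\ \Psi\cdot\frac{\prod_{i,a}(1+x_{i,a})^{c_{i,a}}}{c(R\pi_*\Ss^\vee)^{N}}\ .
\end{equation}
\end{pr}

\noindent
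There is no restriction on $d$ or $N$, and there are no correction terms. Since $\grass(2,N)\cong\grass(N-2,N)$, every Grassmannian is covered in every genus, with the one exception of $\grass(2,4)$ in positive genus. Nothing is claimed in that case.

For $k=1$ the space $\UU$ is a fine compactified universal Jacobian [K-P]. In genus $0$ it is $\M_{0,n}$ itself.

\begin{pr}\label{pn}
Let $\grass=\proj^r$, and let the $i^{th}$ condition have codimension $a_i$. Let $\overline J\rarr\M_{g,n}$ be the compactified Jacobian for a small general perturbation of the degree $d$ polarization
$$\phi=\frac1{r+1}\Big(\frac{r-3}{2}\,\omega+\sum_i(a_i+b_i-1)\,p_i\Big).$$
Let $\LL$ be a universal sheaf, and let $x_i=c_1(\LL_{p_i})$. Then
$$I=\int_{\overline J}\ \Psi\cdot\frac{\prod_i(1+x_i)^{a_i}}{c(R\pi_*\LL)^{r+1}}\ .$$
\end{pr}

\noindent
The invariants of $\proj^2$ are enumerative [Va]. Hence, for $d\geq 2$, the number of irreducible plane curves of degree $d$ and genus $g$ through $n=3d+g-1$ general points is
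$$N_{d,g}=\int_{\overline J}\ \frac{\prod_i(1+x_i)^2}{c(R\pi_*\LL)^3}\ .$$
For Kontsevich's numbers $N_{d,0}$ the integral is over $\M_{0,3d-1}$. The bundle $\LL$ may then be taken to have degree $[\frac{s+1}3]$ on a side of a node which carries $s$ markings and does not carry $p_1$.

Formula (\ref{formula}) controls the dependence of $I$ on the target.

\begin{pr}\label{poly}
Fix $g,n,k,d$ and the $b_i$, with $k\neq2$ or $g=0$. On the set where (\ref{dim}) holds, $I$ is a piecewise polynomial function of $N$ and the $\lambda^i_a$, with finitely many pieces and of degree at most $m-b$. On each piece the polynomial may be taken to be
$$\frac1{(m-b)!}\int_\UU\Psi\cdot\theta^{m-b}\ +\ \text{terms of lower degree},$$
where $\theta=\sum c_{i,a}x_{i,a}-Nc_1(R\pi_*\Ss^\vee)$ is the parabolic determinant class. If $m<b$, then $I=0$.
\end{pr}

\noindent
For $(g,n,d)=(0,3,0)$ this is the known piecewise polynomiality of the Littlewood--Richardson coefficients [Ra].

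Proposition (\ref{main}) is modeled on the formula of Ekedahl, Lando, Shapiro and Vainshtein for Hurwitz numbers [ELSV]. The closest earlier results concern a {\em fixed} domain curve. E.~Witten related the small quantum cohomology of $\grass$ to the Verlinde algebra [W]; see also [A-W], [Be], [R-Z]. The comparison of a space of maps with a projective bundle over the moduli space of bundles is due to A.~Bertram, G.~Daskalopoulos and R.~Wentworth [B-D-W]. A.~Marian and D.~Oprea used it, for large $N$ and $d$, to obtain intersection numbers on the moduli space of bundles as leading terms in $N$ [M-O]. For a varying rational domain, certain Gromov--Witten divisors on $\M_{0,n}$ are identified with conformal block divisors in [B-G]. A formula of the type (\ref{formula}) seems not to have been known, even for the numbers $N_{d,0}$.

The two sides of (\ref{formula}) arise from different compactifications of one problem. The new point is that, for the polarization $u_v$, all degenerate objects in both compactifications are overdetermined. Section (\ref{targets}) deforms the trivial bundle $\oh^N$ and proves a vanishing criterion for cycles on the space of deformations. This is an algebraic substitute for the perturbations of [R-T]. The dimension counts are in section (\ref{counts}). Proposition (\ref{main}) is deduced in section (\ref{compare}). Section (\ref{exam}) contains calculations in small cases and the proofs of Propositions (\ref{pn}) and (\ref{poly}).

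\section{The Stacks $\UU$ And $B$}\label{targets}
\setcounter{subsection}{-1}
\subsection{Summary}
Write $\M=\M_{g,n}$. After $\UU$ is defined, a smooth morphism $B\rarr\M$ with a section $\sigma$ is constructed. Each side of (\ref{formula}) will have the form $\deg(\Psi\cap\sigma^!\gamma)$ for a cycle $\gamma$ on $B$. Lemma (\ref{van}) describes loci in $B$ which do not affect such degrees.

\subsection{Parabolic Sheaves}\label{par}
The following existence theorem is used ([Sch], [Su]; the case without flags is treated in [P2]). Consider a projective family of nodal curves with disjoint sections in the smooth locus, a relatively ample polarization, and rational weights. The slope semistable parabolic torsion free sheaves with fixed discrete invariants form an open and bounded family. They have a coarse moduli space which is projective over the base. Stable sheaves have only scalar automorphisms.

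The scalars will be removed by including a trivialization of the line $S_{1,1}$ in the data.

\begin{lm}\label{exist}
There is an open substack of the stack of parabolic sheaves which is proper and representable over $\M$, contains all stable sheaves, and contains only semistable sheaves.
\end{lm}
\begin{proof}
The numbers $u_v$ are the degrees of a class $u=\alpha\omega+\sum\beta_ip_i$. Perturb $\alpha$, the $\beta_i$ and the $c_{i,a}$ by small general rational amounts, keeping $\Theta(S)=0$. The original values $\Theta(Q)$ lie in $\frac1{2k}\mathbb Z$. The changes in them are given by finitely many linear forms in the perturbation. Thus no nonzero value changes sign.

Suppose the linear form of $Q$ is $t$ times that of $S$. The coefficients of the $c_{i,a}$ give $t\in\{0,1\}$. The other coefficients give $\sum j_v(\omega_v+n_v)=tk(2g-2+n)$. Since $\omega_v+n_v>0$, either $Q=0$ or $Q=S$. So there are no strictly semistable sheaves after the perturbation.

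Let $\omega_{\log}=\omega(\sum p_i)$. For large $l$, the perturbed condition is slope stability of $S\otimes\omega_{\log}^{l}$ for the weights $c_{i,a}/N$ and the ample polarization $l\omega_{\log}-\omega/2-u/N$. The existence theorem applies.
\end{proof}

The part of this stack over $M_{g,n}$ is nonsingular of dimension $m$. Define $\UU$ to be the reduced closure of that part. Only the properties listed in Lemma (\ref{exist}) will be needed. The fibers of $\pi$ are Gorenstein and $\Ss$ is torsion free on them. Therefore $\Ss^\vee$ is flat over $\UU$, and its formation commutes with base change.

\subsection{Targets}
A {\em target} is a stable curve $(C,p_i)$ with a rank $N$ bundle $V$ of degree $0$ on each component, and with complete flags
$$V_{p_i}=V_i^0\supset V_i^1\supset\cdots\supset V_i^N=0$$
indexed by codimension. Targets form an Artin stack $\BB$ which is smooth over $\M$. The trivial bundle with constant flags is a section of $\BB\rarr\M$.

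This section lifts to a Deligne--Mumford chart. Let $\oh(1)=\omega_{\log}^3$. Let $B$ parametrize targets satisfying $H^1(V(1))=0$, together with a surjection
$$H^0(\oh(1))\otimes\oh(-1)^{N}\rarr V .$$
The stack $B$ is open in a vector bundle over an open substack of $\BB$, so $B\rarr\BB$ is smooth. It is also a product of flag bundles over an open set of a relative Quot scheme. Hence $B$ is a nonsingular, separated Deligne--Mumford stack of finite type. The evaluation map onto $\oh^N$, with constant flags, gives a section $\sigma:\M\rarr B$.

\subsection{Negligible Loci}
Let $\Gamma$ be a stable graph of type $(g,n)$. Let $T$ be a nonempty set of vertices, with complement $T'$, and let $b_T=\sum_{v\in T}b_v$. There is a finite gluing map
$$\xi:\M_\Gamma=\M_T\times\M_{T'}\rarr\M,\qquad \M_T=\prod_{v\in T}\M_{g_v,n_v+s_v}.$$
Gluing along the edges with both ends in $T$ gives a family of possibly disconnected curves $C_T$ over $\M_T$. Let $\BB_T\rarr\M_T$ be the stack of rank $N$ bundles of multidegree $0$ on $C_T$, with flags at those $p_i$ which lie on $C_T$. Put $B_\Gamma=B\times_{\M}\M_\Gamma$. Restriction gives a morphism
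\begin{equation}\label{res}
B_\Gamma\rarr\BB_T\times\M_{T'} .
\end{equation}
It is smooth, since bundles on curves are unobstructed and the map $H^1(C,End\,V)\rarr H^1(C_T,End\,V)$ is onto.

Let $W_T\subset\BB_T$ be a closed substack with
\begin{equation}\label{neg}
\operatorname{codim}W_T>\dim\M_T-b_T .
\end{equation}
Take the preimage of $W_T$ in $B_\Gamma$, and then its image in $B$. A closed substack of $B$ is {\em negligible} if it lies in a finite union of such images. A negligible substack may have small codimension in $B$, since no condition is placed on $T'$.

\begin{lm}\label{van}
If $\gamma\in A_*(B)$ is pushed forward from a negligible substack, then $\Psi\cap\sigma^!\gamma=0$.
\end{lm}
\begin{proof}
Proper surjections are onto on rational Chow groups. So it may be assumed that $\gamma$ is the push-forward of a class $\gamma_\Gamma$ on the preimage in $B_\Gamma$ of a single $W_T$.

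Construct a chart $B_T\rarr\BB_T$ with a section $\sigma_T:\M_T\rarr B_T$ in the same way as $B$. Put $B'=B_\Gamma\times_{\BB_T}B_T$. By (\ref{res}), $B'$ is smooth over both $B_\Gamma$ and $B_T\times\M_{T'}$. The sections $\sigma$ and $\sigma_T$ induce a section $\sigma':\M_\Gamma\rarr B'$. If $\gamma'$ is the flat pull-back of $\gamma_\Gamma$ to $B'$, then
$$\sigma^!\gamma=\xi_*\sigma'^!\gamma' .$$

Let $Y$ be the disjoint union of resolutions of the components of the preimage of $W_T$ in $B_T$. Then $Y'=B'\times_{B_T}Y$ is smooth over $Y\times\M_{T'}$, and $\gamma'$ is pushed forward from $Y'$. Since $Y'$ is nonsingular, every class on it has the form $\zeta\cap[Y']$ for an operational class $\zeta$ ([Vi]). Now
$$Y'\times_{B'}\M_\Gamma=(Y\times_{B_T}\M_T)\times\M_{T'} ,$$
and on this stack
$$\sigma'^!(\zeta\cap[Y'])=\zeta\cap\big(\sigma_T^![Y]\times[\M_{T'}]\big).$$
By (\ref{neg}), $\sigma_T^![Y]$ has dimension less than $b_T$. The factors of $\Psi$ with $p_i$ on $C_T$ are pulled back from $\M_T$ and have total degree $b_T$. They annihilate $\sigma_T^![Y]$.
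\end{proof}

\section{Dimension Counts}\label{counts}
From now on, $k\neq2$ or $g=0$.

\subsection{Saturated Subsheaves}
Let $(C,V)$ be a target with dual graph $\Gamma$. A nonzero saturated subsheaf $Q\subset V$ amounts to a choice of subbundles $Q_v$ of the pull-backs of $V$ to the normalized components. Let $j_v$ and $-d_v$ be the rank and degree of $Q_v$, and let $T=\{v:j_v>0\}$.

For a node $e$, let $j_e'$ and $j_e''$ be the ranks on the two branches. Let $j_e$ be the dimension of the intersection of the two corresponding subspaces of $V_e$. The cokernel of $Q\rarr\bigoplus Q_v$ has length $j_e'+j_e''-j_e$ at $e$. Hence
\begin{equation}\label{deg}
\deg Q=-\sum_vd_v-\sum_e\Big(\frac{j_e'+j_e''}2-j_e\Big).
\end{equation}
At a marking, put
$$w_i(Q)=\sum_{h=1}^{N-1}\dim(Q_{p_i}\cap V_i^h).$$
If $p_i$ lies on $v$, the Schubert cell containing $Q_{p_i}$ has codimension $w_i(Q)-\binom{j_v}2$. The {\em type} of $Q$ consists of $\Gamma$, the numbers $j_v,d_v,j_e$, and these cells. Define
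$$\Theta_V(Q)=N\deg Q+\sum_iw_i(Q)+\sum_vj_vu_v ,$$
\begin{align*}
\delta(Q)={}&\sum_{v\in T}\Big(Nd_v+j_v(N-j_v)(1-g_v)+n_v\binom{j_v}2\Big)-\sum_iw_i(Q)\\
&-\sum_ej_e(N-j_e'-j_e''+j_e)+\dim\M_T-b_T .
\end{align*}

\begin{lm}\label{codim}
Fix a type. The points of $\BB_T$ over the interior of $\M_T$, with subbundles $Q_v$ of that type, form a nonsingular stack of dimension
$$\dim\BB_T-(\dim\M_T-b_T)+\delta .$$
If $\delta<0$, the points of $B$ admitting a subsheaf of that type lie in a negligible substack.
\end{lm}
\begin{proof}
On nonsingular curves, pairs $Q_v\subset V_v$ are unobstructed. The dimension of their stack exceeds that of the stack of bundles $V_v$ by
$$\chi\big(\Hom(Q_v,V_v/Q_v)\big)=Nd_v+j_v(N-j_v)(1-g_v).$$
Given these pairs for $v\in T$, it remains to choose gluing isomorphisms at the nodes of $C_T$ and flags at the markings. The gluings with intersection dimension $j_e$ form a double coset in $GL_N$, of codimension $j_e(N-j_e'-j_e''+j_e)$. (At the other nodes of $C$, $j_e=0$.) The flags in the required position form an orbit of the stabilizer of $Q_{p_i}$, of codimension $w_i-\binom{j_v}2$. This gives the first claim.

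The stack is representable and of finite type over $\BB_T$. If $\delta<0$, the closure of its image therefore satisfies (\ref{neg}).
\end{proof}

\subsection{The Basic Identity}
The numbers $u_v$ were chosen for the sake of the next Lemma.

\begin{lm}\label{key}
Let $Q\subset V$ be nonzero and saturated, with all $j_v\leq k$ and $\Theta_V(Q)\geq0$. Then $\delta(Q)<0$, unless $C$ is nonsingular, $Q$ has rank $k$, and $\Theta_V(Q)=0$.
\end{lm}
\begin{proof}
The following identity holds:
\begin{equation}\label{ident}
-\delta(Q)=\Theta_V(Q)+\frac12\sum_e\Big((j_e'-j_e)^2+(j_e''-j_e)^2\Big)+\sum_{v\in T}\epsilon_v ,
\end{equation}
$$\epsilon_v=\frac{k-j_v}{2k}\Big((j_vk-3)(\omega_v+n_v)+n_v+2b_v\Big)+\frac{s_v}2 .$$
To check it, expand $\delta+\Theta_V$ by (\ref{deg}) and the equalities
$$1-g_v=\frac{s_v-\omega_v}2,\qquad \dim\M_{g_v,n_v+s_v}=\frac32\,\omega_v+n_v-\frac{s_v}2 .$$
The terms in $d_v$ and $w_i$ cancel. Distribute $j_v(N-j_v)s_v/2$ among the branches on $v$. The node $e$ then contributes
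$$\frac{j_e'(N-j_e')+j_e''(N-j_e'')}2-N\Big(\frac{j_e'+j_e''}2-j_e\Big)-j_e(N-j_e'-j_e''+j_e),$$
which equals $-\frac12\big((j_e'-j_e)^2+(j_e''-j_e)^2\big)$. The vertex $v\in T$ contributes
$$-\frac{j_v(k-j_v)}2(\omega_v+n_v)+\frac{k-j_v}k\Big(\frac32\,\omega_v+n_v-b_v\Big)-\frac{s_v}2,$$
which equals $-\epsilon_v$. This proves (\ref{ident}).

If $j_v=k$, then $\epsilon_v=s_v/2$. If $j_v<k$ and $k\geq3$, then $\epsilon_v>0$, because $\omega_v+n_v>0$ and $n_v+s_v>0$. If $j_v=1$ and $k=2$, then $g_v=0$ and $\epsilon_v=(2+s_v+2b_v)/4>0$. Thus $\sum\epsilon_v\geq0$, with equality only if $C$ has no nodes and $Q$ has rank $k$.
\end{proof}

\subsection{Stability of Solutions}
A {\em solution} is a target with $C$ nonsingular, together with a subbundle $S\subset V$ of rank $k$ and degree $-d$ such that each $S_{p_i}$ lies in the open Schubert cell of $\lambda^i$. The last condition reads
$$\dim(S_{p_i}\cap V_i^h)=\#\{a:c_{i,a}\geq h\}\qquad\text{for all }h.$$
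The flags $S_{i,a}=S_{p_i}\cap V_i^{c_{i,a}}$ make $S$ a parabolic sheaf. By (\ref{dim}), $\delta(S)=0$. By Lemma (\ref{codim}), solutions form a nonsingular stack $\mathcal Z$ of dimension $\dim\BB-(D-b)$. Let $Z=\mathcal Z\times_\BB B$.

For fixed markings on $\proj^1$, the semistability of isolated solutions is familiar from the quantum Horn problem [Be]. A version for moving curves is required.

\begin{lm}\label{stab}
The points of $B$ admitting a solution which is not stable lie in a negligible substack.
\end{lm}
\begin{proof}
Let $Q=S/K$ be a quotient bundle of rank $0<j<k$ and degree $-d'$, with $\Theta(Q)\leq0$. Let $J_i$ be the set of indices $a$ occurring in $c_i(Q)$. Since $Z$ is of finite type, finitely many data $(j,d',J_i)$ arise over $B$. Fix one, and let $\mathcal Y\rarr\mathcal Z$ be the stack of such flags $K\subset S\subset V$.

Flags of bundles on nonsingular curves are unobstructed. The Schubert cell of $K_{p_i}$ in the Grassmannian of $S_{p_i}$ has codimension $\sum_{a\in J_i}a-\binom{j+1}2$. As in Lemma (\ref{codim}), $\dim\mathcal Y=\dim\mathcal Z+\chi_1$, where
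$$\chi_1=jd-kd'+j(k-j)(1-g)-\sum_i\Big(\sum_{a\in J_i}a-\binom{j+1}2\Big).$$

Next fix the target and $K$, and let the subbundle $S/K\subset V/K$ vary. The condition at $p_i$ is that its fiber lie in a certain cell for the induced flag of $(V/K)_{p_i}$. This cell has codimension $\sum_{a\in J_i}\lambda^i_a$. Hence the fibers of $\mathcal Y\rarr\BB$ have, at every point, dimension at least
\begin{align*}
\chi_2&=\chi\big(\Hom(Q,V/S)\big)-\sum_i\sum_{a\in J_i}\lambda^i_a\\
&=(N-k)d'+jd+j(N-k)(1-g)-\sum_i\sum_{a\in J_i}\lambda^i_a .
\end{align*}
The image of $\mathcal Y$ in $\BB$ therefore has codimension at least $D-b+\chi_2-\chi_1$. Comparison with the definition of $\Theta$ gives
$$\chi_2-\chi_1=-\Theta(Q)+j\Big(\frac{(k-j)(2g-2+n)}2-\frac{D-b}k\Big).$$
The last parenthesis is at least $n/6$ if $k\geq3$, and at least $1/2$ if $k=2$ and $g=0$. So the codimension exceeds $D-b$. This is (\ref{neg}) for the graph without edges.
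\end{proof}

\begin{lm}\label{good}
There is a negligible $W\subset B$ such that, at every point of $B\setminus W$:
\begin{enumerate}
\item[(i.)] If $Q\subset V$ is nonzero and saturated, with all $j_v\leq k$ and $\Theta_V(Q)\geq0$, then $C$ is nonsingular, $Q$ has rank $k$, and $\Theta_V(Q)=0$.
\item[(ii.)] Every solution is stable.
\end{enumerate}
\end{lm}
\begin{proof}
The $d_v$ are bounded below because $B$ is of finite type. The inequality $\Theta_V(Q)\geq0$ bounds their sum above. So only finitely many types occur in (i). Apply Lemmas (\ref{codim}), (\ref{key}) and (\ref{stab}).
\end{proof}

\section{Two Compactifications}\label{compare}

\subsection{Stable Maps}
Let $\KK\rarr B$ parametrize the following data over a target $(C,V)$: a prestable pointed curve $C'$ whose stabilization is identified with $C$, and a subbundle $S'$ of rank $k$ and degree $-d$ of the pull-back of $V$ to $C'$. The induced map from $C'$ to the Grassmann bundle $\grass(k,V)$ is required to be stable. The stack $\KK$ is proper over $B$. Indeed, a limit exists uniquely as a stable map to $\grass(k,V)$, and its projection to $C$ is still the stabilization because $\M$ is separated.

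Let $\mathfrak M$ be the stack of prestable curves. The complex $R\pi_*\Hom(S',V/S')$ gives a perfect obstruction theory for $\KK$ relative to the nonsingular stack $\mathfrak M\times_{\M}B$. By base change ([B-F], Proposition 7.2),
$$\sigma^![\KK]^{vir}=[\M_{g,n}(\grass,d)]^{vir}.$$
Let $\Omega_i\subset\grass(k,V_{p_i})$ be the family over $B$ of Schubert varieties of $\lambda^i$. Intersect $[\KK]^{vir}$ with the refined pull-backs of the $\Omega_i$ under evaluation. The result is a class $\alpha_1$ on $Z_1=\bigcap ev_i^{-1}(\Omega_i)$. Its push-forward $\gamma_1\in A_*(B)$ satisfies
\begin{equation}\label{one}
\deg(\Psi\cap\sigma^!\gamma_1)=I .
\end{equation}

\begin{lm}\label{maps}
Over $B\setminus W$, $Z_1=Z$ and $\alpha_1=[Z]$.
\end{lm}
\begin{proof}
Take a point of $Z_1$. Restrict $S'$ to the components of $C'$ which are not contracted in $C$. This defines a saturated $Q\subset V$ with all $j_v=k$.

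The rest of $C'$ consists of rational trees, each lying over one point $y\in C$. Suppose $S'$ has degree $-t$ on such a tree. Its Euler characteristic there is $k-t$. So the fibers of $S'$ along the tree contain a common subspace of $V_y$ of dimension at least $k-t$ (the kernel of [Bu]). If $y$ is a node $e$, then $j_e\geq k-t$. If $y=p_i$, the tree carries the $i^{th}$ marking, and
$$w_i(Q)\geq\sum_ac_{i,a}-(N-1)t .$$
Both inequalities hold with $t=0$ where there is no tree. The $d_v$ and the numbers $t$ add up to $d$. By (\ref{deg}) and (\ref{dim}), $\Theta_V(Q)\geq t_0$, where $t_0$ is the sum of the $t$ over the nonsingular points of $C$.

Away from $W$, Lemma (\ref{good}) shows that $C$ is nonsingular and $\Theta_V(Q)=t_0=0$. By stability of the map there are no trees, so $C'=C$ and $S'=Q$. Then $w_i(Q)=\sum_ac_{i,a}$ for each $i$, which places $Q_{p_i}$ in the open cell of $\Omega_i$. The point thus lies in the open substack $Z\subset Z_1$.

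By Lemma (\ref{codim}), both $\KK$ and $Z$ are nonsingular of the expected dimension at such points. Hence $\alpha_1=[Z]$.
\end{proof}

\subsection{Homomorphisms from Parabolic Sheaves}
On $\UU\times_{\M}B$, represent $R\pi_*(\Ss^\vee\otimes V)$ by a complex of bundles $E_0\rarr E_1$ with $E_0\neq 0$. Let $A_i$ be the quotient of $\Hom(\Ss_{p_i},V_{p_i})$ by the subbundle of maps sending $\Ss_{i,a}$ into $V_i^{c_{i,a}}$ for all $a$. The bundle $A_i$ has a filtration with factors
$$(\Ss_{i,a}/\Ss_{i,a-1})^\vee\otimes V_{p_i}/V_i^{c_{i,a}} .$$

Let $\proj(E_0)$ be the bundle of lines in $E_0$. The zero locus of $\oh(-1)\rarr E_1$ parametrizes nonzero homomorphisms $\varphi:S\rarr V$ up to scale. On this locus $\varphi$ gives a section of $\bigoplus A_i(1)$. Let $Z_2$ be the zero locus of that section. The two localized top Chern classes, applied to $[\proj(E_0)]$, give a class $\alpha_2$ on $Z_2$.

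The element $F=E_1-E_0+\sum A_i$ of $K$-theory has rank
$$\sum_{i,a}c_{i,a}-N\big(d+k(1-g)\big)=m-b-1,$$
by (\ref{dim}). The push-forward of $\alpha_2$ to $\UU\times_{\M}B$ is therefore $c_{m-b}(F)$. Along $\sigma$, the bundle $V$ and its flags are trivial, so $c(F)$ restricts to the fraction in (\ref{formula}). The push-forward $\gamma_2\in A_*(B)$ of $\alpha_2$ thus satisfies
\begin{equation}\label{two}
\deg(\Psi\cap\sigma^!\gamma_2)=\int_{\UU}\Psi\cdot\frac{\prod_{i,a}(1+x_{i,a})^{c_{i,a}}}{c(R\pi_*\Ss^\vee)^{N}}\ .
\end{equation}
The Chern class of degree one more than the rank is unchanged by tensoring with a line bundle. So in the integral, $\Ss$ may be twisted by any rational line bundle from $\UU$.

\begin{lm}\label{homs}
Over $B\setminus W$, $Z_2=Z$ and $\alpha_2=[Z]$.
\end{lm}
\begin{proof}
Take a point of $Z_2$. The image $Q$ of $\varphi$ is a nonzero torsion free quotient of a semistable sheaf, so $\Theta(Q)\geq0$. Let $Q'\subset V$ be its saturation. Let $\ell$ be the length of $Q'/Q$, and $\ell_i$ the length at $p_i$. Then $\deg Q'=\deg Q+\ell$.

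Fix $i$, and put $a(h)=\#\{a:c_{i,a}\geq h\}$. The number $c_i(Q)$ is the sum over $1\leq h\leq N-1$ of the dimensions of the images of $S_{i,a(h)}$ in $Q_{p_i}$. The $h^{th}$ image maps to $Q'_{p_i}\cap V_i^h$, with kernel of dimension at most $\ell_i$. Hence $w_i(Q')\geq c_i(Q)-(N-1)\ell_i$, and
$$\Theta_V(Q')\geq\Theta(Q)+\ell\geq0 .$$
Away from $W$, Lemma (\ref{good}) shows that $C$ is nonsingular, $Q$ has rank $k$, $\ell=0$, and $w_i(Q')=\sum_ac_{i,a}$. So $\varphi$ embeds $S$ as a solution.

Conversely, every solution away from $W$ is stable and so defines a point of $\UU$. These correspondences are inverse in families. For the flags, this holds because the space of flags $S_{i,a}\subset V_i^{c_{i,a}}$ is the resolution of $\Omega_i$ from [K-L], which is an isomorphism over the open cell. The trivialization of $S_{1,1}$ is accounted for by taking $\varphi$ up to scale. Thus $Z_2=Z$ as stacks over $B\setminus W$.

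Along $Z$ the stack $\proj(E_0)$ is nonsingular, and $Z$ has the expected codimension in it. Hence $\alpha_2=[Z]$.
\end{proof}

\subsection{The Formula}
By Lemmas (\ref{maps}) and (\ref{homs}), $\gamma_1$ and $\gamma_2$ have the same restriction to $B\setminus W$. By excision, $\gamma_1-\gamma_2$ is pushed forward from $W$. Lemma (\ref{van}) gives
$$\Psi\cap\sigma^!\gamma_1=\Psi\cap\sigma^!\gamma_2 .$$
Proposition (\ref{main}) now follows from (\ref{one}) and (\ref{two}).

\section{Examples}\label{exam}

\subsection{Projective Space}
Let $k=1$, $N=r+1$, $c_{i,1}=a_i$ and $\LL=\Ss^\vee$. The torsion free quotients of $S$ are its restrictions $S_A$, modulo torsion, to subcurves $A$. Let $\phi_A$ be the degree of $\phi$ on $A$. The definitions give
$$\Theta(S_A)=(r+1)(\deg S_A+\phi_A).$$
This is the stability condition of a compactified Jacobian. If $\LL$ is invertible and $A$ meets its complement in $s_A$ points, it reads
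$$|\deg(\LL|_A)-\phi_A|<s_A/2 .$$
Hence $\UU=\overline J$, and Proposition (\ref{pn}) is the case $k=1$ of Proposition (\ref{main}).

In genus $0$, stable sheaves are invertible. The degree on each side of a node is the integer nearest to $\phi_A$, and $\overline J=\M_{0,n}$. For plane curves through points, a side with $s$ markings has $\phi_A=(2s+1)/6$. Breaking ties in favor of the side containing $p_1$ yields the degrees stated in the introduction.

\subsection{Conics in $\proj^2$}
Here $n=5$, and $\LL$ has degree $1$ on both sides of every node. The bundle $R=\pi_*\LL$ has rank $3$. Twist $\LL$ so that $c_1(R)=0$. The linear series maps the markings to five distinct points of a conic. Three of them become collinear exactly on the boundary divisor which separates them from the other two, so
$$x_i+x_j+x_l=\Delta_{ijl}.$$
The equalities $\Delta_{123}^2=-1$ and $\Delta_{123}\Delta_{124}=0$ give $x_i^2=-7/9$ and $x_ix_j=2/9$. The bundle $R$ surjects onto $\LL_{p_1}\oplus\LL_{p_2}$, so $ch_2(R)=2x_1^2+x_1x_2=-4/3$. Therefore
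$$N_{2,0}=2\Big(\sum x_i\Big)^2-\Big(\sum x_i^2-3\,ch_2(R)\Big)=\frac{10}9-\frac19=1 .$$

\subsection{Genus One, Degree One in $\proj^3$}
Take two point conditions, so $\phi=(p_1+p_2)/2$. Let $q$ be the third marking of $\M_{1,3}$, and let $\Delta_J$ be the divisor where the markings $J$ lie on a rational tail. Twist the sheaf $\oh(q)$ over $\Delta_{12}$ so that it has degree $1$ on the tail. This defines a birational morphism $\M_{1,3}\rarr\overline J$. Let $\eta$ be the Hodge class and $E=\Delta_{12q}$. After a further twist by $\oh(\Delta_{12})$ from the base,
$$x_i=\Delta_{iq},\qquad c(R\pi_*\LL)=\frac{1-\eta+\Delta_{12}-E}{1-\eta+\Delta_{12}}\ .$$
Let $h$ be the point class of the second factor of $E=\M_{1,1}\times\proj^1$. On $E$, the classes $x_1,x_2,\Delta_{12}$ restrict to $h$, and $E$ restricts to $-\eta-h$. Also $x_1x_2=0$, $x_i^3=1/24$ and $\int_E\eta h=1/24$. Proposition (\ref{pn}) gives
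$$I=\frac2{24}+\int_E(1+6h)\Big(\frac4{1+2h}-\frac{6(\eta+h)}{(1+2h)^2}+4(\eta+h)^2\Big)=\frac2{24}-\frac4{24}=-\frac1{12}.$$
This is the known contribution of the line through the two points.

\subsection{Lines in $\grass(2,4)$}
Let $(g,n,d)=(0,3,1)$. Then $m=0$, and $\UU$ is a point or is empty. A quotient line bundle has $\Theta(Q)=4\deg Q+\sum c_i(Q)-7/2$. The general parabolic sheaf is $\oh\oplus\oh(-1)$ with three general lines. In the two cases below, $\Theta$ is smallest for the quotient by a subbundle $\oh(-1)$ containing two of the lines:
$$\begin{array}{llrr}
\text{classes}&\text{weights }c_{i,a}&\min\Theta&\ \ I\\
\sigma_2,\ \sigma_{11},\ \sigma_{22}\ \ &(3,0),\ (2,1),\ (3,2)\ \ &1/2&1\\
\sigma_2,\ \sigma_{2},\ \sigma_{22}&(3,0),\ (3,0),\ (3,2)&-1/2&0
\end{array}$$
These values agree with the quantum products $\sigma_2*\sigma_{11}=q$ and $\sigma_2*\sigma_2=\sigma_{22}$.

\subsection{Piecewise Polynomiality}
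Fix $g,n,k,d$ and the $b_i$. The stack of all parabolic sheaves is then independent of $N$ and the $c_{i,a}$. For each quotient $Q$, the number $\Theta(Q)$ is an affine linear function of these variables. Apart from $\deg Q$, there are finitely many possibilities for the discrete data of $Q$. Also $|\Theta(Q)/N-\deg Q|$ is uniformly bounded, because $0\leq c_{i,a}<N$. So only finitely many of these functions vanish or change sign.

Their zero sets form a finite hyperplane arrangement. On each cell of the arrangement, of any dimension, the stable sheaves and the semistable sheaves do not vary. One stack $\UU$ therefore has the properties of Lemma (\ref{exist}) on the whole cell. On $\UU$, the fraction in (\ref{formula}) equals
$$\exp\Big(\sum c_{i,a}\log(1+x_{i,a})-N\log c(R\pi_*\Ss^\vee)\Big).$$
The exponent is linear in $N$ and the $c_{i,a}$. It has no term of codimension $0$, and its term of codimension $1$ is $\theta$. The codimension $m-b$ part of the exponential is thus a polynomial of degree at most $m-b$, with top part $\theta^{m-b}/(m-b)!$. This proves Proposition (\ref{poly}).

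\end{document}
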